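\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\one}{\mathbf{1}}

\title{Tight Integrality Gaps for Path Cover and $(1,2)$-TSP,\\ with Applications in the Semi-Streaming Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Qian, Schalekamp, Williamson and van Zuylen conjectured in 2011 that the subtour LP for the Traveling Salesman Problem with distances one and two has integrality gap $\frac{10}{9}$. The best general upper bound was $\frac54$. We prove the conjectured bound for every instance with $n\ge36$ vertices. Among smaller instances, only six values of $n$ remain open, and there the bound holds up to an additive $\frac13$.

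Our main tool is a tight theorem for the Maximum Path Cover Problem: every graph has a path cover with at least $\frac89$ times the value of the natural linear relaxation. We also approximate this relaxation deterministically in $\mathrm{poly}(\frac1\epsilon)$ semi-streaming passes. This gives factors $\frac89-\epsilon$ for path cover and $\frac{10}9+\epsilon$ for $(1,2)$-TSP, improving the previous semi-streaming factors $\frac57-\epsilon$ and $\frac97+\epsilon$. The values are computed in polynomial time, and the solutions themselves by exhaustive search in the stored subgraph.
\end{abstract}

\section{Introduction}

In $(1,2)$-TSP, every pair among $n$ vertices has distance one or two, and we look for a shortest Hamiltonian cycle. The problem is $\mathsf{APX}$-hard \cite{PY}. It is essentially the problem of covering the graph of distance-one pairs with few vertex-disjoint paths.

A semi-streaming algorithm \cite{FKMSZ} reads the edges in a few passes and has $O(n\cdot\mathrm{polylog}(n))$ bits of memory. Alipour, Farokhnejad and M\"omke \cite{AFM} asked how the approximation factor for $(1,2)$-TSP depends on the number of passes. By combining two matchings, they improved the factor $\frac32$ of Behnezhad et al.~\cite{BRRS} to $\frac43+\epsilon$ in $\mathrm{poly}(\frac1\epsilon)$ passes. Alipour and Nowzari \cite{AN} reached $\frac97+\epsilon$ with three matchings.

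A stronger bound on the optimum, which can still be approximated in a stream, is the \emph{subtour LP}:
\[
\LP=\min\Big\{\sum_e c_ex_e \;:\; x\ge0,\ \ x(\delta(v))=2\ \ \forall v,\ \ x(\delta(S))\ge2\ \ \forall\,\emptyset\ne S\subsetneq V\Big\}.
\]
Its \emph{integrality gap} is the largest possible value of $\OPT/\LP$, where $\OPT$ is the cost of an optimal tour. For general metrics the gap is famously conjectured to be $\frac43$. For distances one and two there are instances with ratio $\frac{10}9$ \cite{W}, and Qian, Schalekamp, Williamson and van Zuylen \cite{QSWZ} conjectured that these are the worst.

\begin{framed}
\noindent\textbf{Question.} Is the integrality gap of the subtour LP for $(1,2)$-TSP equal to $\frac{10}{9}$, and can this factor be reached in few passes?
\end{framed}

\textbf{Maximum Path Cover}: A \emph{path cover} is the edge set of a family of vertex-disjoint paths, and a maximum path cover (MPC) is one with the most edges. Let $\rho(G)$ be its size. The counterpart of the subtour LP is
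\[
\rho^*(G)=\max\big\{x(E)\;:\;x\ge0,\ \ x(\delta(v))\le2\ \ \forall v,\ \ x(E[S])\le|S|-1\ \ \forall\,\emptyset\ne S\subseteq V\big\}.
\]

\begin{framed}
\noindent\textbf{Result 1 (Formally as Theorem \ref{thm:mpc}).} Every graph satisfies $\rho(G)\ge\frac89\rho^*(G)$, and the constant $\frac89$ is best possible.
\end{framed}

\textbf{$(1,2)$-TSP}: Qian et al.~\cite{QSWZ} bounded the gap by $\frac54$ in general and by $\frac{26}{21}$ when $\LP=n$. They proved the conjecture for certain half-integral LP solutions and checked it by computer for $n\le12$. Mnich and M\"omke \cite{MM} proved it when $\LP=n$ and some optimal solution has subcubic support. We make no assumption on the LP solution.

\begin{framed}
\noindent\textbf{Result 2 (Formally as Theorem \ref{thm:tsp}).} Every instance of $(1,2)$-TSP with $n\ge36$ vertices satisfies $\OPT\le\frac{10}9\LP$, and equality holds for arbitrarily large instances.
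\end{framed}

Together with the computation in \cite{QSWZ}, our proof covers every $n$ except $15,16,17,25,26$ and $35$. For these six values we only obtain $\OPT\le\frac{10}9\LP+\frac13$.

\textbf{Semi-streaming}: We compute a sparse, nearly optimal solution of the path cover relaxation and apply Result 1 to its support.

\begin{framed}
\noindent\textbf{Result 3 (Formally as Theorems \ref{thm:stream} and \ref{thm:streamtsp}).} There are deterministic semi-streaming algorithms with $\mathrm{poly}(\frac1\epsilon)$ passes and approximation factors $\frac89-\epsilon$ for MPC and $\frac{10}9+\epsilon$ for $(1,2)$-TSP.
\end{framed}

These algorithms compute the approximate value in polynomial time. To output a path cover or a tour they use exponential time after the last pass, within the same memory bound.

\subsection*{Further related work}

Offline, Papadimitriou and Yannakakis \cite{PY} gave a $\frac76$-approximation for $(1,2)$-TSP, Berman and Karpinski \cite{BK} gave $\frac87$, and Zhong \cite{Z} recently showed that $k$-Opt achieves $\frac{11}{10}+\epsilon$. These factors are measured against an optimal tour, so they do not bound the integrality gap.

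Schalekamp, Williamson and van Zuylen \cite{SWZ} showed that a cheapest $2$-factor costs at most $\frac{10}9\LP$ in every metric. Result 2 says that, with distances one and two, requiring a single cycle does not worsen this bound. Reed \cite{R} covered every connected cubic graph with $\lceil n/9\rceil$ paths. Alipour \cite{A} studied semi-streaming estimation of the subtour LP for general edge costs.

\subsection{Notation}

Graphs are simple. We write $\delta(v)$ for the edges at $v$, $E[S]$ for the edges inside $S$, $x(D)=\sum_{e\in D}x_e$, and $\one_S$ or $\one_v$ for indicator vectors. Vectors are compared coordinatewise. We write $F+A-B$ for $(F\cup A)\setminus B$.

An \emph{instance} $(G,b)$ is a graph $G=(V,E)$ with capacities $b(v)\in\{1,2\}$. A vertex whose capacity is lowered to $0$ is deleted. Let $n_i$ be the number of vertices of capacity $i$. A path cover of $(G,b)$ is an acyclic edge set with degrees at most $b$, and $\rho(G,b)$ is the largest size of one. We omit $b$ when it is unchanged, and abbreviate $\rho=\rho(G,b)$.

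A vector $x\ge0$ is \emph{feasible} if $x(\delta(v))\le b(v)$ for all $v$ and $x(E[S])\le|S|-1$ for all nonempty $S\subseteq V$. It is \emph{weakly feasible} if it is feasible, or if $|V|\ge5$ and only the constraint for $S=V$ fails.

\section{Technical Overview and Our Contribution}

We prove by induction that every feasible $x$ satisfies
\begin{equation}\label{eq:main}
9\rho(G,b)\ \ge\ 8x(E)-n_1 .
\end{equation}
The plan follows the proof of the Tutte--Berge formula through Gallai's lemma (see \cite{LP}). There, one first removes the vertices that every maximum matching covers. One then shows that a maximum matching misses only one vertex in each remaining component.

The first half adapts directly. If a local change lowers $\rho$ at least as much as it lowers $x(E)$, induction applies. An instance on which our changes do not work is called irreducible.

The second half does not adapt directly, because switching along an alternating path can create a cycle. We turn this obstacle into a count. A path end that is blocked by a cycle of length at least five receives five private vertices, and $4.5$ vertices per path end are enough for \eqref{eq:main}. We record such ends in a subgraph that we call a \emph{frame}. The ends without private vertices are its \emph{stubs}. Our version of Gallai's lemma says that an irreducible instance has a frame with at most one stub.

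Two lemmas carry the proof. Lemma \ref{lem:exchange} rebuilds a frame around a new maximum path cover, keeping the private vertices disjoint and creating stubs only where we ask for them. Lemma \ref{lem:cycle} shows that, in an irreducible instance, triangles and $4$-cycles obstruct no more than long cycles do. Together they let us push a stub across any edge, and hence collect all stubs at one vertex.

The first lemma uses rotations in the style of P\'osa \cite{P} and the usual device of choosing a solution closest to a given one. The threshold five is familiar from the exchange property of $2$-matchings without triangles and $4$-cycles, due to Kobayashi, Szab\'o and Takazawa \cite{KST}. We do not use their theorem.

\section{A Tight Integrality Gap for MPC}

We first prove \eqref{eq:main} and give the streaming algorithm. The proofs of the two main lemmas follow in Sections \ref{sec:exchange} and \ref{sec:cycle}.

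\begin{definition}
An instance is \emph{irreducible} if $G$ is connected, $|V|\ge2$, and the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item Let $d\in\Gamma\subseteq V$ with $|\Gamma|\ge2$, and let $D\subseteq E[\Gamma]$. If $|\Gamma|\le4$ or two vertices cover all edges of $D$, then
$\rho(G-D,\,b-\one_{\Gamma\setminus\{d\}})\ge\rho-|\Gamma|+2$.
\item Let $(s,a,t,c)$ be a $4$-cycle on a set $K$ of capacity-two vertices, with $ac\notin E$. Then $G-E[K]$ has a path cover with at least $\rho-2$ edges, at most one of which meets $\{s,t\}$.
\end{enumerate}
\end{definition}

For an edge $e=uw$, taking $\Gamma=\{u,w\}$ in (R1) gives
\begin{equation}\label{eq:half}
\rho(G-e,\,b-\one_w)=\rho .
\end{equation}

\begin{lemma}\label{lem:reduce}
Suppose \eqref{eq:main} holds for all feasible vectors of all instances with total capacity less than $b(V)$. If a weakly feasible $x$ violates \eqref{eq:main} for $(G,b)$, then $(G,b)$ is irreducible.
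\end{lemma}

\begin{proof}
Clearly $|V|\ge2$. If $G$ were disconnected, we could sum \eqref{eq:main} over its components.

Let $(G',b')$ be an instance of smaller total capacity and let $j$ be an integer. Suppose it has at most $n_1+j$ vertices of capacity one and a feasible vector of value at least $x(E)-j$. Then $9\rho(G',b')\ge8x(E)-n_1-9j>9(\rho-j)$, so
\begin{equation}\label{eq:drop}
\rho(G',b')\ge\rho-j+1 .
\end{equation}
To check feasibility below, note that if $z$ has capacity one, then the constraints for sets containing $z$ follow from those for sets avoiding $z$.

For (R1), set $x$ to zero on $D$. To meet the new capacity of $v\in\Gamma\setminus\{d\}$, it suffices to remove a further $\max\{0,1-x(\delta(v)\cap D)\}$ from the edges at $v$. Let $S$ be the set of those $v$ for which this amount is positive. The total loss is at most
\[
x(D)+\sum_{v\in S}\big(1-x(\delta(v)\cap D)\big)\le|S|+x(D\cap E[\Gamma\setminus S])\le|\Gamma|-1 .
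\]
If $\Gamma\setminus S=V$ and $x$ is not feasible, the last step uses $x(D)\le4\le|V|-1$. Now apply \eqref{eq:drop} with $j=|\Gamma|-1$.

For (R2), delete $E[K]$ and identify $s$ and $t$ to a vertex $z$ of capacity one, merging parallel edges and adding their values. Then lower the values at $z$ until they sum to at most one. We have $x(E[K])\le3$, all affected edges meet $\{s,t\}$, and the edges meeting $\{s,t\}$ have total value at most $4$. So the loss is at most $3$, and \eqref{eq:drop} with $j=3$ gives (R2).
\end{proof}

\subsection{Analysis of the Integrality Gap}

A \emph{stub} at $v$ is an extra edge from $v$ to a new dummy leaf. Stubs count towards degrees. The edges of $G$ are called \emph{real}, and the word vertex never refers to a dummy leaf.

A \emph{preframe} $J$ is a spanning subgraph of $G$ with some stubs, in which every vertex $v$ has degree at most $b(v)$, except that vertices of capacity two may have degree three. The vertices of degree three are the \emph{centers}. We write $h_J(v)$ for the number of stubs at $v$.

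\begin{definition}
A \emph{frame} is a preframe with the following properties.
\begin{enumerate}[label=(F\arabic*)]
\item Every vertex $v$ that is not a center has degree exactly $b(v)$.
\item Every cycle has length at least five and contains a center.
\item Every center is the middle vertex of a path in the frame on five capacity-two vertices, called its \emph{territory}. The territories are pairwise vertex-disjoint.
\end{enumerate}
\end{definition}

Frames exist, since we may use stubs only. A \emph{pruning} of a preframe is obtained by deleting distinct edges $e_s$, one at each center $s$. Its degrees are at most $b$. A frame $J$ \emph{carries} a path cover $F$ if $F$ together with all stubs of $J$ is a pruning of $J$. In that case $\deg_F\le b-h_J$. If $J$ has $k$ centers, then counting degrees and territories gives
\begin{equation}\label{eq:count}
b(V)-2|F|=k+h_J(V),\qquad n_2\ge5k .
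\end{equation}

\begin{lemma}\label{lem:open}
Suppose a pruning $F$ of a preframe has exactly one cycle $Z$, and $Z$ contains a center $t$. Then $F+e_t-g$ is an acyclic pruning for either edge $g$ of $Z$ at $t$.
\end{lemma}

\begin{proof}
The cycle $Z$ is a component of $F$. The other end of $e_t$ is a dummy leaf, a non-center that lost an edge, or a center that lost at least two. So it has degree at most one in $F$ and lies outside $Z$.
\end{proof}

Our first main lemma holds in every instance. It is proved in Section \ref{sec:exchange}.

\begin{lemma}\label{lem:exchange}
Let $H$ be a frame, let $0\le U\le b$ be an integer vector, and put $r=\rho(G,b-U)$. Suppose that $\rho(G,b-U+\one_v)=r$ whenever $U(v)>h_H(v)$. Then some frame $J$ with
\[
U\le h_J\le\max(U,h_H)
\]
carries a path cover with $r$ edges.

The same holds if $H$ is the union of a cycle $Z_0$ on at least five capacity-two vertices and a frame of $G-V(Z_0)$, provided that no maximum path cover of $(G,b-U)$ has a component with vertex set $V(Z_0)$.
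\end{lemma}

Let $B$ be a nonnegative integer vector on $V$. A cycle $Z$ of capacity-two vertices is \emph{$B$-closed} if $\rho(G-V(Z))=\rho-|Z|+1$ and $G-V(Z)$ has a frame with at most $B(v)$ stubs at each of its vertices $v$. Note that $\rho(G-V(Z))\le\rho-|Z|+1$ always holds.

\begin{lemma}\label{lem:close}
Let a frame $J$ carry $F$. Let $A$ be a set of real edges outside $J$ with $\deg_A\le h_J$ and $|F|+|A|=\rho+1$. If every cycle of $F+A$ contains $A$, then $F+A$ has exactly one cycle, and this cycle is $h_J$-closed.
\end{lemma}

\begin{proof}
The set $F+A$ has degrees at most $b$ and more than $\rho$ edges, so it has a cycle $Z$. Its cycles are disjoint, so $Z$ is unique. Insert $A$ into $J$ in place of stubs. If $Z$ contained a center, Lemma \ref{lem:open} would give a path cover with $\rho+1$ edges. So $Z$ is a component without centers, and it meets no territory. Deleting it leaves a frame of $G-V(Z)$ and a path cover with $\rho+1-|Z|$ edges.
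\end{proof}

Our second main lemma is proved in Section \ref{sec:cycle}.

\begin{lemma}\label{lem:cycle}
If a vertex $w$ of an irreducible instance lies on a $B$-closed cycle, then $G$ has a frame $J$ with $h_J\le B+\one_w$.
\end{lemma}

We can now prove our version of Gallai's lemma.

\begin{lemma}\label{lem:gallai}
An irreducible instance has a frame with at most one stub that carries a maximum path cover. If $p$ is a vertex of capacity one, we can require that there is no stub outside $p$.
\end{lemma}

\begin{proof}
Let $H$ be a frame and $e=uw$ an edge of $G$. We show how to \emph{push from $u$ to $w$}, that is, how to find a frame with no stub at $u$ and at most $h_H(v)$ stubs at every $v\ne u,w$.

Suppose first that $e\notin H$. By \eqref{eq:half}, Lemma \ref{lem:exchange} applies in $G-e$ with $U=\one_w$. It gives a frame that has a stub at $w$ and carries $\rho$ edges. If it has no stub at $u$, we are done. Otherwise Lemma \ref{lem:close} with $A=\{e\}$ gives a $B$-closed cycle through $e$, where $B$ is zero on the cycle and equals $h_H$ elsewhere. Lemma \ref{lem:cycle} then gives the required frame. In both cases $w$ ends with at most $\max\{1,h_H(w)\}$ stubs.

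If $e\in H$, apply Lemma \ref{lem:exchange} in $G$ with $U=\one_w$. We are done, directly or by the first case, unless the new frame contains $e$ and has stubs at both $u$ and $w$. Then $u$ is not a center, since otherwise $w$ would be a non-center with a stub and two edges of the territory of $u$. Likewise $w$ is not a center. Hence $\{u,w\}$ is a component. We replace $e$ by two stubs and use the first case.

Now take a rooted spanning tree and push from each vertex to its parent, children first. Afterwards all stubs are at the root. If there are two, the root has no real edge in the frame, so one more push leaves at most one stub. For the second statement, use $p$ as the root. Finally, apply Lemma \ref{lem:exchange} with $U=0$.
\end{proof}

\begin{theorem}\label{thm:mpc}
Inequality \eqref{eq:main} holds for every instance and every feasible $x$. In particular, $\rho(G)\ge\frac89\rho^*(G)$ for every graph $G$.
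\end{theorem}

\begin{proof}
Take a counterexample of least total capacity. It is irreducible by Lemma \ref{lem:reduce}. Let the frame from Lemma \ref{lem:gallai} have $k$ centers and $h\le1$ stubs. By \eqref{eq:count}, the failure of \eqref{eq:main} says that
\[
\Phi:=18n_2+11n_1-9(k+h)-16x(E)<0 .
\]
If $n_1\le1$, then $x(E)\le n_1+n_2-1$ gives $\Phi\ge2n_2-9k+2>0$. So $n_1\ge2$, and $x(E)\le n_2+n_1/2$ gives
\[
0>\Phi\ge2(n_2-5k)+k+3n_1-9h .
\]
This forces $h=1$ and $n_1=2$. Then $k$ is odd by \eqref{eq:count}, and therefore $k=1$, $n_2=5$, $\rho=5$ and $x(E)>\frac{47}8$.

It remains to exclude this seven-vertex instance. Let $p,q$ have capacity one and let $W$ be the other five vertices. Apply Lemma \ref{lem:gallai} with $p$. By \eqref{eq:count}, the frame has one center and a stub at $p$. It therefore has six edges on $W\cup\{q\}$. By (F2), they form a $5$-cycle $C$ on $W$ and an edge from $q$ to $W$. By symmetry, $p$ also has a neighbor in $W$.

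We claim that the edges other than $pq$ have total value at most $\frac{11}2$. Let $N\subseteq W$ be the set of vertices adjacent to $p$ or $q$. If $|N|=1$, the value is at most $2+x(E[W\setminus N])\le5$. Otherwise $p$ and $q$ have distinct neighbors in $W$. Since $\rho=5$, there is no Hamiltonian path from $p$ to $q$, so a neighbor of $p$ and a neighbor of $q$ are never consecutive on $C$. Write $C=(v_0,\dots,v_4)$ with $pv_0,qv_2\in E$. Then $v_1\notin N$. The edges $v_1v_3$ and $v_1v_4$ are absent, because of the paths $v_0v_4v_3v_1v_2$ and $v_0v_1v_4v_3v_2$. So $v_1$ is adjacent only to $v_0$ and $v_2$. There are two cases.
\begin{itemize}
\item $N=\{v_0,v_2\}$. All edges except $pq$ and $v_3v_4$ meet $v_0$ or $v_2$, so the value is at most $5$.
\item Up to symmetry, $v_3\in N$. Then $qv_3\in E$. As above, $v_4$ is adjacent only to $v_0$ and $v_3$, and $v_0$ is the only neighbor of $p$ in $W$. Apart from $pq$, the edges avoiding $v_0$ are $v_1v_2,v_2v_3,v_3v_4,qv_2,qv_3$. Twice their value is at most $x(\delta(v_2))+x(\delta(v_3))+x(\delta(q))+x_{v_1v_2}+x_{v_3v_4}\le7$. So the value is at most $2+\frac72$.
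\end{itemize}
Thus $x(E)\le\frac{11}2+x_{pq}$, where $x_{pq}=0$ if the edge is absent. Also $x(E)\le x(E[W])+2-x_{pq}\le6-x_{pq}$. Averaging gives $x(E)\le\frac{46}8$, a contradiction.
\end{proof}

The constant is tight. The \emph{net} is a triangle with a pendant edge at each corner. Values $\frac12$ on the triangle and $1$ on the pendant edges are feasible and sum to $\frac92$. A subgraph of maximum degree two with $i$ triangle edges and $j$ pendant edges has $2i+j\le6$ and $j\le3$, so $i+j\le4$.

\subsection{Implementation in the Semi-Streaming Model}

Algorithm \ref{alg:lp} is a standard Lagrangian method, analyzed by a quadratic potential as in \cite{N}. It puts prices on the degree constraints and repeatedly builds a greedy forest of bounded degree.

\begin{algorithm}[h]
\caption{A sparse fractional path cover of $G$, for $0<\epsilon<1$.}\label{alg:lp}
\begin{algorithmic}[1]
\State Set $\Delta=\lceil6/\epsilon\rceil$, $M=\Delta^3$, $T=\Delta^4$, and $q_v=0$ for all $v$.
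\For{$i=1,\dots,T$}
\State Set $F_i=\emptyset$. The profit of an edge $uv$ is $\pi_{uv}=M-q_u-q_v$.
\For{$\theta=M,M-1,\dots,1$}
\State In one pass, add each edge with $\pi_e\ge\theta$ that keeps $F_i$ a forest of degree at most $\Delta$.
\EndFor
\State Set $q_v=\max\{0,\,q_v+\deg_{F_i}(v)-2\}$ for all $v$.
\EndFor
\State \Return $x=\frac{1}{T(1+1/\Delta)}\sum_i\one_{F_i}$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:lp}
Algorithm \ref{alg:lp} uses $O(\epsilon^{-7})$ passes and $O(n\epsilon^{-4})$ words, and returns a feasible $x$ with $x(E)\ge(1-\epsilon)\rho^*(G)$.
\end{lemma}

\begin{proof}
The resource bounds are immediate. No edge at $v$ is chosen while $q_v\ge M$, so $q_v\le M+\Delta$ throughout. Hence $\sum_i\deg_{F_i}(v)\le2T+M+\Delta\le2T(1+1/\Delta)$. Since each $F_i$ is a forest, $x$ is feasible.

Let $x^*$ be optimal, with value $\rho^*$ and degree vector $d^*\le2$. Fix a round, let $d$ be the degree vector of $F_i$, and let $F^\theta$ be the forest after pass $\theta$. Every edge of profit at least $\theta$ lies within a component of $F^\theta$ or meets one of its at most $2|F^\theta|/\Delta$ vertices of degree $\Delta$. These edges therefore have $x^*$-value at most $(1+4/\Delta)|F^\theta|$. Summing over $\theta$ gives $\pi(F_i)\ge\pi\cdot x^*-4M\rho^*/\Delta$, that is,
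\[
M|F_i|\ge(1-4/\Delta)M\rho^*+q\cdot(d-d^*).
\]
The vector $\frac2\Delta\one_{F_i}$ is feasible, so $\|d\|^2\le2\Delta|F_i|\le\Delta^2\rho^*$. Also $\|d^*\|^2\le4\rho^*\le\Delta^2\rho^*$. The new price of $v$ is at most $|q_v+d_v-d^*_v|$, so $\|q\|^2$ grows by at most $2q\cdot(d-d^*)+2\Delta^2\rho^*$. Hence $q\cdot(d-d^*)$ averages at least $-\Delta^2\rho^*$ over the rounds. The average of $|F_i|$ is thus at least $(1-5/\Delta)\rho^*$, and $x(E)\ge(1-6/\Delta)\rho^*$.
\end{proof}

By Theorem \ref{thm:mpc}, the stored graph $\bigcup_iF_i$ has a path cover with at least $\frac89x(E)\ge\frac89(1-\epsilon)\rho(G)$ edges. Exhaustive search finds it without another pass. This proves the following.

\begin{theorem}\label{thm:stream}
A deterministic algorithm finds a $(\frac89-\epsilon)$-approximate MPC with $O(\epsilon^{-7})$ passes and $O(n\epsilon^{-4})$ words. If only the approximate size is required, it runs in polynomial time.
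\end{theorem}

\subsection{Proof of Lemma \ref{lem:exchange}}\label{sec:exchange}

We choose a path cover as close to $H$ as possible and extend it by edges of $H$. We then establish (F1), (F2) and (F3) in turn.

Make $\max\{U(v),h_H(v)\}$ stubs available at each vertex $v$. The first $h_H(v)$ of them belong to $H$, and the first $U(v)$ are \emph{reserved}. A set of real edges and available stubs is \emph{admissible} if it is acyclic, has degrees at most $b$, and contains all reserved stubs. It then has at most $r$ real edges. Among the admissible sets with $r$ real edges, call those with the most edges in $H$, stubs included, \emph{optimal}.

We use the following \emph{swap rule}. Let $F$ be optimal, let $A\subseteq H\setminus F$ consist of real edges, and let $D\subseteq F$ with $|D|=|A|$. Suppose $F+A-D$ is acyclic and has degrees at most $b$.
\begin{itemize}
\item If $D$ contains no stub, then $D\subseteq H$ and $F+A-D$ is optimal. This follows from the choice of $F$.
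\item If $D$ contains exactly one stub, at $v$ say, then this stub belongs to $H$. Otherwise we would have $U(v)>h_H(v)$ and $\rho(G,b-U+\one_v)>r$.
\end{itemize}

A \emph{state} of a preframe $J$ is an optimal set that is a pruning of $J$ in which all deleted edges are real edges of $H$. A \emph{skeleton} is a preframe that has a state. Every optimal set is a skeleton, and every cycle of a skeleton contains a center.

A cycle with exactly one center is a \emph{loop}. Its center is called a \emph{base}, and the third edge at the base is its \emph{stem}. A stem lies on no cycle.

\begin{claim}\label{cl:center}
Let $s$ be a center of a skeleton $J$, and let $f$ be an edge of $J$ at $s$ that is not the stem of $s$. Then $f\in H$. If $f$ is real, some state omits it.
\end{claim}

\begin{proof}
Take a state $F$. We may assume $f\in F$. If the pruning $F+e_s-f$ is acyclic, the swap rule proves the claim. Otherwise it has a unique cycle $Z$, which passes through $s$ and avoids $f$. Since $f$ is not the stem of $s$, the cycle $Z$ contains another center $t$. Choose an edge $g\ne e_s$ of $Z$ at $t$. By Lemma \ref{lem:open}, the pruning $F+e_s+e_t-f-g$ is acyclic, and the swap rule applies again.
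\end{proof}

Call $u$ \emph{unsaturated} in $J$ if $\deg_J(u)<b(u)$. Since $\deg_H(u)\ge b(u)$, such a vertex has an edge in $H\setminus J$.

\begin{claim}\label{cl:extend}
Let $u$ be unsaturated in a skeleton $J$, and let $e\in H\setminus J$ be an edge at $u$. Then $e=us$ is real, and one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $J+e$ is a skeleton with the new center $s$.
\item $s$ is unsaturated, and $e$ closes a path component of $J$ into a cycle of $H$.
\end{enumerate}
\end{claim}

\begin{proof}
Take a state $F$. If $e$ were a stub, $F+e$ would contradict optimality. So $e=us$ is real, and there are four cases.
\begin{enumerate}
\item \emph{$s$ is a center of $J$.} Since $\deg_H(s)\le3$, some edge $f$ of $J$ at $s$ is outside $H$, and so $f\in F$. By Claim \ref{cl:center}, $f$ is the stem of $s$. The loop does not contain $u$, so $F+e-f$ is acyclic. This contradicts the swap rule.
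\item \emph{$\deg_J(s)=b(s)=1$.} The edge $f$ of $J$ at $s$ is outside $H$, and $F+e-f$ is acyclic. This is the same contradiction.
\item \emph{$\deg_J(s)=b(s)=2$.} Then (i) holds with $e_s=e$.
\item \emph{$s$ is unsaturated.} Then $F+e$ is a pruning of the preframe $J+e$ with $r+1$ real edges, so it has a cycle $Z$. By Lemma \ref{lem:open}, $Z$ has no center. So $Z-e$ is a component of $J$. The swap rule, applied to $F+e-g$ for each $g\in Z-e$, gives $Z\subseteq H$. \qedhere
\end{enumerate}
\end{proof}

\paragraph{Property (F1).}
Call a skeleton \emph{full} if it has no unsaturated vertex. We show that a skeleton $J$ with the most edges is full. Otherwise Claim \ref{cl:extend}(ii) gives a cycle $Z\subseteq H$ such that $Z-e$ is a component of $J$ and of its states. Under the second hypothesis of the lemma, this implies $Z\ne Z_0$. So in either case $Z$ contains a center $t$ of $H$.

Let $g$ be an edge of $Z$ at $t$, and let $e'$ be the edge of $H$ at $t$ outside $Z$. Then $J+e-g$ is a skeleton of the same size, in which $t$ is an unsaturated end of the component $Z-g$. Since $e'\ne g$, the edge $e'$ does not close this component. Claim \ref{cl:extend}(i) now gives a larger skeleton, a contradiction.

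\begin{claim}\label{cl:move}
Let $J$ be a full skeleton. Let $sv\in J$ join a center $s$ to a non-center $v$, and suppose that $sv$ is not a stem. Then every edge of $H\setminus J$ at $v$ is a real edge $vs'$, and $J-sv+vs'$ is a full skeleton in which $s'$ replaces $s$ as a center.
\end{claim}

\begin{proof}
By Claim \ref{cl:center}, $J-sv$ is a skeleton. Its only unsaturated vertex is $v$, so Claim \ref{cl:extend}(i) applies.
\end{proof}

\paragraph{Property (F2).}
Choose a full skeleton $J$ with the fewest cycles of length at most four, and suppose that $Z$ is such a cycle. Some edge $vv'$ of $Z$ is outside $H$. By Claim \ref{cl:center}, neither $v$ nor $v'$ is a center. Since $Z$ contains a center $s$ and $|Z|\le4$, we may assume $sv\in Z$.

The vertex $v$ has an edge $vs'\in H\setminus J$, and $J'=J-sv+vs'$ is a full skeleton by Claim \ref{cl:move}. It does not contain $Z$. By the choice of $J$, it has a cycle $Z'$ of length at most four through $vs'$.

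Let $z$ be the other neighbor of $v'$ in $J$. Both $Z$ and $Z'$ contain the path $vv'z$. Hence either $z=s$, or $zs\in Z$ and so $zs\in H$ by Claim \ref{cl:center}. In the same way, $z=s'$ or $zs'\in H$. As $s\ne s'$ and $vs,vs'\in H$, the graph $H$ contains the triangle $vss'$ or the $4$-cycle $vszs'$. This is impossible, so $J$ satisfies (F2).

\paragraph{Property (F3).}
Give each base of $J$ a territory inside its loop, which has at least five vertices. For the other centers we use the following consequence of Claim \ref{cl:center}.
\begin{itemize}
\item[$(*)$] A center of a skeleton that is not a center of $H$ is a base, and both of its $H$-edges lie on its loop.
\end{itemize}

Let $s$ be a center of $J$ that is not a base. Its three edges belong to $H$, so it is a center of $H$. Let $saa'$ be one of the two halves of its territory in $H$. Neither $a$ nor $a'$ is a center of $H$. The \emph{thread} of $sa$ is the path of $J$ that starts with $sa$ and continues until it reaches a center or a leaf. It does not return to $s$, since $s$ is not a base. We show that $a$ and $a'$ are inner vertices of this thread.

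If $a$ were a center of $J$, then by $(*)$ its loop would contain the second center $s$. So $a$ is an inner vertex. If $aa'\in J$ and $a'$ were a center of $J$, its loop would contain $a$ and hence $s$. So in this case $a'$ is an inner vertex too.

If $aa'\notin J$, then by Claim \ref{cl:move} and $(*)$, the vertex $a'$ is a new base of $J-sa+aa'$, with $aa'$ on its loop. This loop avoids $s$, since otherwise its part from $a$ to $s$ would form a loop of $J$ with $sa$. So the thread follows this loop from $a$ to $a'$, as required.

The new territory of $s$ consists of $s$ and the first two inner vertices of each of its two chosen threads. These threads are disjoint from all loops, and distinct threads share no inner vertex. If a thread is chosen from both ends, it has at least four inner vertices, because the territories in $H$ are disjoint. So the new territories are disjoint.

Thus $J$ is a frame. Its stubs are available and include the reserved ones, and it carries the $r$ real edges of any of its states. \qed

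\subsection{Proof of Lemma \ref{lem:cycle}}\label{sec:cycle}

Fix an irreducible instance, a vector $B$ and a vertex $w$. We assume throughout that
\begin{equation}\label{eq:no}
\text{$G$ has no frame $J$ with $h_J\le B+\one_w$,}
\end{equation}
and we show that $w$ lies on no $B$-closed cycle. We begin with long cycles.

\begin{claim}\label{cl:long}
No $B$-closed cycle $Z$ of length at least five contains $w$ or a neighbor of $w$.
\end{claim}

\begin{proof}
Let $H$ be the union of $Z$ and the frame of $G-V(Z)$. If $w\in Z$, add a stub at $w$, making it a center with a territory in $Z$. This contradicts \eqref{eq:no}.

Suppose $w\notin Z$ has a neighbor on $Z$. By \eqref{eq:half}, $\rho(G,b-\one_w)=\rho$. No maximum path cover of $(G,b-\one_w)$ has a component with vertex set $V(Z)$. Indeed, we could make that path end at the neighbor of $w$ and join it to $w$, obtaining $\rho+1$ edges. So the second part of Lemma \ref{lem:exchange} applies with $U=\one_w$, contradicting \eqref{eq:no}.
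\end{proof}

\paragraph{Patterns and links.}
Now let $K\ni w$ be the vertex set of a $B$-closed cycle of length three or four. We study how the rest of the graph can attach to $K$.

Let $G_0$ be obtained from $G$ by deleting $E[K]$ and possibly other edges that meet $K$. For each $y$ in some set $Y\subseteq V\setminus K$ of neighbors of $K$, we also add to $G_0$ a capacity-one vertex $\hat y$ adjacent only to $y$. The vertices of $K$ and the vertices $\hat y$ are the \emph{terminals}. Unless stated otherwise, $G_0=G-E[K]$ and $Y=\emptyset$. Claims \ref{cl:links} and \ref{cl:join} hold for every choice.

A \emph{pattern} $P$ assigns to each terminal $v$ an integer $0\le P(v)\le b(v)$. We write patterns as formal sums, such as $2a+s+t$, and $|P|$ for the sum of the entries. Define $f(P)$ so that $\rho(G-K)+f(P)$ is the largest size of a path cover of $G_0$ with degrees at most $P$ at the terminals.

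Then $f(0)=0$, and adding one unit to a pattern raises $f$ by zero or one. Also $f(v)=0$ for every terminal $v$. Otherwise we could append a Hamiltonian path of $G[K]$ and obtain $\rho+1$ edges, after identifying $v$ with a neighbor of $y$ in $K$ if $v=\hat y$. We use four terms.
\begin{itemize}
\item $P$ is \emph{realizable} if $G_0$ has a frame with exactly $b(v)-P(v)$ stubs at each terminal $v$ and at most $B(v)$ stubs at each other vertex. The pattern $0$ is realizable.
\item $P$ is \emph{essential} if removing any unit from it lowers $f$.
\item A terminal $v$ is \emph{free} if the pattern $v$ is realizable.
\item A \emph{link} is a pattern $u+v$ with $f(u+v)=1$. It is a \emph{self-link} if $u=v$. Links are essential.
\end{itemize}

\begin{claim}\label{cl:links}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item Let $P$ be realizable, and let $Q$ satisfy $f(Q+v)=f(Q)$ whenever $Q(v)<P(v)$. Then some $P'$ with $\min(P,Q)\le P'\le Q$ and $f(P')=f(Q)$ is realizable, by a frame carrying a path cover that attains $f(Q)$. In particular, every essential pattern is realizable in this way.
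\item If $P$ is realizable and contains a non-free terminal $v$, then it contains a link $u+v$.
\item If $f(Q)\ge1$ and $Q$ has at most two units on free terminals, then $Q$ contains a link.
\item Let $u+v$ be a link, where $v$ is not free and is linked to no terminal in $Q$. If $Q+u+v$ is a pattern, then $f(Q+u+v)>f(Q)$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Apply Lemma \ref{lem:exchange} in $G_0$, with $U=b-Q$ on the terminals and $U=0$ elsewhere. For an essential pattern $Q$, take $P=0$.

(b) Otherwise (a) applies with $Q=v$ and shows that $v$ is free.

(c) A minimal $Q'\le Q$ with $f(Q')\ge1$ is essential, hence realizable. If it contains a non-free terminal, use (b). Otherwise $|Q'|\le2$, and $Q'$ is a link.

(d) Suppose $f(Q+u+v)=f(Q)$. Then (a) applies to the realizable pattern $u+v$ and the pattern $Q+v$. It gives a realizable $P'$ with $v\le P'\le Q+v$, which contradicts (b).
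\end{proof}

\begin{claim}\label{cl:join}
Let $P$ be essential with $f(P)=|P|/2$, and let $F$ be the path cover from Claim \ref{cl:links}(a), without its edges $y\hat y$. Let $A\subseteq E(G)\setminus E(G_0)$ have degree $2-P(v)$ at each $v\in K$, degree $P(\hat y)$ at each $y\in Y$, and degree zero elsewhere. Suppose every cycle of $F+A$ contains $A$, as is the case when $A$ is a path. Then $A$ lies on a $B$-closed cycle whose other edges belong to $G_0$.
\end{claim}

\begin{proof}
Since $P$ is essential, the carried path cover has degree exactly $P$ at the terminals. Delete the vertices $\hat y$ from the frame, turning its edges $y\hat y$ into stubs. With $j=\sum_yP(\hat y)$, we have
\[
|F|=\rho-|K|+1+|P|/2-j,\qquad |A|=|K|-|P|/2+j .
\]
So Lemma \ref{lem:close} applies. All stubs in excess of $B$ are at vertices of $A$, and these lie on the cycle.
\end{proof}

Every case below ends with the next claim. In each use, the deleted set $D=E(G)\setminus E(G_0)$ and the set $\Gamma=K\cup Y$ satisfy the hypothesis of (R1).

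\begin{claim}\label{cl:self}
Suppose (R1) applies to $D$ and $\Gamma$, and at most one terminal is free. Then some link is not a self-link.
\end{claim}

\begin{proof}
Suppose all links are self-links. For $d\in K$, let $Q_d$ have two units on $d$ and one on every other terminal. Adding the edges $y\hat y$ to the path cover from (R1) shows that $f(Q_d)\ge1$. By Claim \ref{cl:links}(c), $2d$ is a link. Add these links one at a time, starting with the free vertex if $K$ has one. Claim \ref{cl:links}(d) gives $f(\sum_{d\in K}2d)\ge|K|$. So $G$ has a path cover with $\rho+1$ edges, which is impossible.
\end{proof}

Finally, if $G[K]$ has a Hamiltonian path from $v$ to $w$, then $v$ is not free. Otherwise, adding this path to a frame that realizes $v$ would contradict \eqref{eq:no}. In particular, the two neighbors of $w$ on the cycle are not free.

\paragraph{Cycles of length four.}
Let the cycle be $(w,u,w',u')$. We reach a contradiction in five steps.

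\medskip\noindent\emph{Step 1: the two ends of a Hamiltonian path of $G[K]$ are not linked.}
Otherwise Claim \ref{cl:join}, with this path as $A$, gives a $B$-closed cycle through all of $K$. It has a further vertex, since $G_0$ has no edge inside $K$. This contradicts Claim \ref{cl:long}. In particular, consecutive vertices of the cycle are not linked.

\medskip\noindent\emph{Step 2: $w+w'$ and $u+u'$ are not both links.}
Otherwise $P=w+w'+u+u'$ has $f(P)\ge2$ by Claim \ref{cl:links}(d), as $u$ is not free. Any three vertices of $K$ include a consecutive pair, so their sum has value at most one. Hence $P$ is essential and $f(P)=2$.

Let $F$ be as in Claim \ref{cl:join}, and consider $A_1=\{wu,w'u'\}$ and $A_2=\{uw',u'w\}$. A cycle of $F+A_i$ with just one edge of $A_i$ comes from a path of $F$ between the ends of that edge. This cannot happen for both values of $i$, since the two paths would share exactly one end. So Claim \ref{cl:join} applies to some $A_i$. It gives a $B$-closed cycle of length at least six through $w$, contradicting Claim \ref{cl:long}.

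\medskip\noindent\emph{Step 3: at most one terminal is free.}
Suppose both $w$ and $w'$ are free. Then $uu'\notin E$, because of the path $w'uu'w$. By (R2), one of $2u+2u'+w$ and $2u+2u'+w'$ has positive value. By Claim \ref{cl:links}(c) and Step 1, one of $2u$, $2u'$ and $u+u'$ is a link.

Suppose $2u$ is a link; the case $2u'$ is symmetric. Claim \ref{cl:links}(a) with $P=w'$, together with Step 1, shows that $w'+2u$ is realizable. Adding the path $w'u'w$ contradicts \eqref{eq:no}.

So $u+u'$ is a link. A path cover attaining it uses edges $uz$ and $u'z'$. For the rest of this step, delete all other edges at $u$ and $u'$ from $G_0$. The link remains, and $w$ and $w'$ stay free. By Claim \ref{cl:links}(a) and Step 1, both $w+u+u'$ and $w'+u+u'$ are realizable. The frames realizing them contain $uz$ and $u'z'$.
\begin{itemize}
\item If $z\ne z'$, add the path $uw'u'$ to the first frame in place of stubs. Every new cycle has length at least five. If all cycles contain a center, we have a frame contradicting \eqref{eq:no}. Otherwise the component of $u$ is a cycle without centers, and it avoids $w$. Replace the stub at $w$ by the edge $wu$, and give the new center $u$ a territory in that cycle. This contradicts \eqref{eq:no} as well.
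\item If $z=z'$, use the second frame. There $z$ is not a center, since its territory would have to continue beyond $u$ or $u'$. So $uzu'$ is a component. Adding $w'u$ and $u'w$ in place of stubs contradicts \eqref{eq:no}.
\end{itemize}

\noindent\emph{Step 4: the cycle can be written as $(s,a,t,c)$ so that $ac\notin E$, $a+c$ is not a link, and $2a$ is a link.}
Here $w$ may be any of the four vertices. By Steps 1--3 and Claim \ref{cl:self}, exactly one pair of opposite vertices is linked. Call it $s,t$, and call the other pair $a,c$. Then $ac\notin E$, by Step 1 applied to the path $sact$. By (R2) and Claim \ref{cl:links}(c), one of $2a+2c+s$ and $2a+2c+t$ contains a link. This link is $2a$ or $2c$, and by symmetry we may assume that it is $2a$.

\medskip\noindent\emph{Step 5: removing the common neighbors of $s$ and $t$.}
Let $Y$ be the set of common neighbors of $s$ and $t$ outside $K$. Redefine $G_0$ by deleting $E[K]$ and all edges between $\{s,t\}$ and $Y$, and adding the terminals $\hat y$. All deleted edges meet $s$ or $t$, so (R1) applies. No new links or free terminals arise within $K$, and $2a$ is still a link.

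First, no $\hat y$ is linked to $a$ or $c$. Otherwise Claim \ref{cl:join}, with the path $ascty$ or $csaty$, would contradict Claim \ref{cl:long}. So each of $a$ and $c$ can be linked only to itself.

Second, no $\hat y$ is free. Otherwise $\hat y$ is realizable, and by Claim \ref{cl:links}(a) so is $\hat y+2a$. If $w\in\{c,a\}$, replace $y\hat y$ in the first frame by the path $ysatc$ or $yscta$, respectively. If $w\in\{t,s\}$, replace it in the second frame by $ysct$ or $ytcs$, respectively. Each choice contradicts \eqref{eq:no}. So at most one terminal is free.

By Claim \ref{cl:self}, there is a link $p+q$ with $p\ne q$. Both $p$ and $q$ are among $s$, $t$ and the vertices $\hat y$. One of $a$ and $p$ is not free, so Claim \ref{cl:links}(d) gives $f(2a+p+q)\ge2$. Removing any unit leaves a pattern that contains $a+p$ or $a+q$, and so has value at most one. Thus $2a+p+q$ is essential with value two.

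Apply Claim \ref{cl:join} with $A$ equal to $sct$, $scty$, $tcsy$ or $yscty'$, according as $p+q$ is $s+t$, $s+\hat y$, $t+\hat y$ or $\hat y+\hat y'$. In $G_0$, the vertices $s$ and $t$ are nonadjacent, have no common neighbor, and have no neighbor in $Y$. So the resulting $B$-closed cycle has length at least five. It contains $s$, $c$ and $t$, hence $w$ or a neighbor of $w$. This contradicts Claim \ref{cl:long}.

\paragraph{Triangles.}
Let $|K|=3$. Only $w$ can be free, so Claim \ref{cl:self} gives a link between two distinct vertices of $K$. Claim \ref{cl:join}, with the Hamiltonian path between them, gives a $B$-closed cycle of length at least four through $w$. We have excluded all such cycles. \qed

\section{$(1,2)$-TSP}

Let $G=(V,E)$ be the graph of distance-one pairs, with all capacities two. Completing a maximum path cover to a tour gives $\OPT\le2n-\rho(G)$. A solution of the subtour LP may violate the constraint $x(E)\le n-1$, which is why Lemma \ref{lem:reduce} allows weakly feasible vectors.

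\begin{theorem}\label{thm:tsp}
Every instance of $(1,2)$-TSP with $n\ge5$ vertices satisfies
\[
\OPT\le\max\left\{\frac{10}9\LP,\ \ n+\left\lfloor\frac{n+5}{10}\right\rfloor\right\}.
\]
In particular, $\OPT\le\frac{10}9\LP$ for all $n\ge9$ outside $\{15,16,17,25,26,35\}$. For these six values, $\OPT\le\frac{10}9\LP+\frac13$.
\end{theorem}

\begin{proof}
Let $x$ be the restriction to $E$ of an optimal solution of the subtour LP. Then $x$ is weakly feasible, $x(E)\le n$, and $\LP=2n-x(E)$. If $9\rho(G)\ge8x(E)$, then
\[
\OPT\le2n-\tfrac89x(E)\le\tfrac{10}9\big(2n-x(E)\big)=\tfrac{10}9\LP .
\]
Otherwise $G$ is irreducible, by Theorem \ref{thm:mpc} and Lemma \ref{lem:reduce}. Lemma \ref{lem:gallai} and \eqref{eq:count} then give $2n-2\rho(G)\le\frac n5+1$. So $\OPT\le n+j$, where $j=\lfloor\frac{n+5}{10}\rfloor$.

Since $\LP\ge n$, we have $n+j\le\frac{10}9\LP$ unless $10j-5\le n\le9j-1$. For $n\ge9$ this leaves the six listed values. They have $j\ge2$, so $j-\frac n9\le\frac{5-j}9\le\frac13$.
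\end{proof}

The cases $n\le8$ are covered by the computation of Qian et al.~\cite{QSWZ}, who verified $\OPT\le\frac{10}9\LP$ for all $n\le12$.

The matching lower bound is known \cite{W,QSWZ}, and we recall it for completeness. Take a $2$-connected cubic graph on $2m$ vertices, subdivide each edge once, and replace each original vertex by a triangle. Let the result, which has $9m$ vertices, be the graph of distance-one pairs. Put value $\frac12$ on triangle edges and $1$ on the other edges. Each triangle split by a cut contributes one to that cut. By $2$-connectivity, a cut that splits $i\le1$ triangles also contains at least $2-i$ edges of value one. Hence $\LP=9m$. The edges form $2m$ edge-disjoint nets, and a tour uses at most four edges of each. So $\OPT\ge10m$.

\subsection{Implementation in the Semi-Streaming Model}

\begin{theorem}\label{thm:streamtsp}
A deterministic algorithm finds a $(\frac{10}9+\epsilon)$-approximate tour for $(1,2)$-TSP with $O(\epsilon^{-7})$ passes and $O(n\epsilon^{-4})$ words. If only the approximate cost is required, it runs in polynomial time for every fixed $\epsilon$.
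\end{theorem}

\begin{proof}
If $n<2/\epsilon$, store the instance and solve it exactly. Otherwise run Algorithm \ref{alg:lp} with accuracy $\epsilon/2$ on the distance-one pairs, and report $2n-\frac89x(E)$. By Theorem \ref{thm:mpc}, a maximum path cover of the stored graph extends to a tour of at most this cost. Put $\alpha=\frac89(1-\frac\epsilon2)$. Since $\rho(G)\ge2n-\OPT-1$ and $\OPT\ge n\ge2/\epsilon$,
\[
2n-\tfrac89x(E)\le2n-\alpha\rho(G)\le(2-\alpha)\OPT+1\le\left(\tfrac{10}9+\epsilon\right)\OPT . \qedhere
\]
\end{proof}

\section{Future Work}

The conjecture of Qian et al.\ is now a finite problem. By the proof of Theorem \ref{thm:tsp}, the distance-one graph of a counterexample is irreducible. It needs exactly two paths on $15$, $16$ or $17$ vertices, three paths on $25$ or $26$ vertices, or four paths on $35$ vertices.

Our proof works with maximum path covers, so it does not give a polynomial-time rounding algorithm. Such an algorithm would remove the exhaustive search from Theorems \ref{thm:stream} and \ref{thm:streamtsp}.

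Finally, we do not know whether Theorem \ref{thm:mpc} extends to nonnegative edge weights, which would give a corresponding bound for Max-TSP. Our swap rule relies on exchanging one edge for another at no cost, and this fails in the weighted case.

\end{document}
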